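# On the width of conjugacy classes in arithmetic groups of higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that conjugacy classes have finite width in three families of $S$-arithmetic groups of $S$-rank at least two over number fields: spin groups in at least five variables, special unitary groups in at least four variables over a quadratic extension, and groups of type $\mathsf C$ (with one exception in type $\mathsf C_3$). The bound has the form conjectured by Avni and Meiri, who obtained it under the Generalized Riemann Hypothesis for certain spin groups in at least 17 variables. In particular, every lattice in $\mathrm{Sp}_{2n}(\mathbb R)$, $n\geqslant2$, cocompact or not, has finite commutator width and carries no unbounded conjugation-invariant norm.

## 1. Introduction

Fix a number field $K$, a finite set $S$ of places of $K$ that includes the archimedean ones, and an absolutely almost simple simply connected $K$-group $G$. Write $\mathbb A(S)$ for the ring of adeles with the components in $S$ removed, and put $\mathrm{rk}_S\,G=\sum_{v\in S}\mathrm{rk}_{K_v}G$. A *congruence subgroup* is a group $G(K)\cap U$, where $U$ is a compact open subgroup of $G(\mathbb A(S))$.

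The *width* of a symmetric subset $X\ni1$ of a group $\Gamma$ is the least $k\leqslant\infty$ such that $X^k=\langle X\rangle$. For $\gamma\in\Gamma$, let $\mathrm{gcl}_\Gamma(\gamma)$ consist of $1$ and the conjugates of $\gamma^{\pm1}$, and let $\mathrm{wid}_\Gamma(\gamma)$ be its width. The congruence subgroup problem asks what a conjugacy class generates. The following conjecture of Avni and Meiri [AM2, §1.1] predicts how fast it does so.

> **(W)** *If $\mathrm{rk}_S\,G\geqslant2$ and $\Gamma$ is a congruence subgroup, then there is a constant $C$ such that for all $\gamma\in\Gamma$*
> $$\mathrm{wid}_\Gamma(\gamma)\leqslant C\cdot\max\{1,\ \mathrm{wid}_{G(K_v)}(\gamma)\ :\ v\text{ real},\ G(K_v)\text{ compact}\}.$$

The right-hand side is finite. So (W) implies that every conjugation-invariant norm on $\Gamma$ is bounded, and that the set of values of every word has finite width. For cocompact lattices the first assertion is listed as open in [KLM] (see also [GK]). The second was asked for the commutator word by Burger and Monod [BM], and conjectured for all words in [AM1].

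For Chevalley groups such statements are derived from bounded generation ([CK], [Ta]; see [GK], [AM3]). This is impossible for anisotropic $G$, by [CRRZ]. The only result we know in the anisotropic case is that of [AM2]. It assumes GRH and proves (W) for spin groups of anisotropic forms in at least 17 variables, provided that either $S$ contains a nonarchimedean place, or the form splits over $\mathbb A(S)$, the congruence kernel is trivial and some local rank in $S$ is at least two.

To state our results, let $D$ be $K$, a quadratic étale $K$-algebra, or a quaternion $K$-algebra, with its standard involution, and put $d=\dim_KD$. Let $h$ be a nondegenerate hermitian form on a free right $D$-module $V$ of rank $n$, and let $\mathbf U$ be its isometry group. Put $G=\mathrm{Spin}(h)$ if $d=1$ and $G=\mathrm{SU}(h)$ otherwise. We consider three cases:

* (a) $d=1$ and $n\geqslant5$;
* (b) $d=2$ and $n\geqslant4$;
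* (c) $d=4$ and $n\geqslant2$, where for $n=3$ we require that $D$ split at some place of $S$.

**Theorem A.** *Conjecture* (W) *holds in cases* (a), (b) *and* (c).

**Theorem B.** *Let $\mathcal G$ be a connected semisimple Lie group with finite center, without compact factors, and of real rank at least two. Assume that its simple factors have type $\mathsf B_l$ or $\mathsf C_l$ with $l\geqslant2$, and are not all locally isomorphic to $\mathrm{Sp}(2,1)$. Then in every irreducible lattice of $\mathcal G$ all conjugacy classes and all words have finite width, and all conjugation-invariant norms are bounded.*

*Cocompact lattices with these properties also exist in $\mathrm{SL}_n(\mathbb R)$ and $\mathrm{SL}_n(\mathbb C)$ for $n\geqslant4$, in $\mathrm{SU}(p,q)$ for $p,q\geqslant2$, and in $\mathrm{SO}(p,q)$ for $p,q\geqslant2$, $p+q\geqslant5$.*

To our knowledge, no cocompact lattice in a simple Lie group of higher rank was previously known unconditionally to have finite commutator width.

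As in [AM2] and [AM4], we pass to an ultrapower ${}^*K$. There the problem splits into a centrality statement and the computation of a metaplectic kernel. For centrality we use the geometric method of Kneser [Kn].

GRH enters [AM2] in the second step. We treat that step by adapting the scheme that Prasad and Rapinchuk [PR2] devised for the centrality of the ordinary congruence kernel. It has two parts. Commuting lifts of the local groups allow one to divide out all but finitely many places, leaving a semi-local problem. The necessary relations come from the rational points of the centralizer of a semisimple element, and approximation in this torus is needed only up to a bounded exponent. The outcome is the following theorem, in which an *internal* congruence subgroup is an ultraproduct of congruence subgroups.

**Theorem C.** *Let $d=4$ and $n\geqslant2$, or let $d=2$ and $n\geqslant4$ be even, and assume $\mathrm{rk}_S\,G>0$. Let $\chi$ be an abstract homomorphism of an internal congruence subgroup to an abelian group. Suppose that for each $r\in\mathbf U({}^*K)$ the identity $\chi(rgr^{-1})=\chi(g)$ holds on some internal congruence subgroup, which may depend on $r$. Then $\chi$ has finite image on some internal congruence subgroup.*

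Our constants are not effective. We do not treat (W) for groups outside (a)–(c), such as $\mathrm{SL}_1$ of a division algebra, or over function fields.

## 2. Preliminaries on products of conjugacy classes

Throughout, $G$ is one of the groups above and $\mathrm{rk}_S\,G>0$. Note that $G$ is isotropic at every nonarchimedean place. We use freely the following facts about simply connected semisimple groups [PlR, Chs. 6, 7]:

* weak approximation, and strong approximation away from any place at which all $K$-simple factors are isotropic;
* the vanishing of $H^1$ at nonarchimedean places, and the bijectivity of $H^1(K,\cdot)\to\prod_{v\mid\infty}H^1(K_v,\cdot)$;
* the generation of $G(K_v)$ by unipotent elements when $G$ is $K_v$-isotropic.

We also use the Hasse–Minkowski theorem, weak approximation on quadrics, and Dirichlet's theorem that every ray class contains infinitely many primes of degree one.

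For a subgroup $\Omega$, put
$$\mathcal C_\Omega(\gamma)=\{a\gamma a^{-1}\cdot b\gamma^{-1}b^{-1}: a,b\in\Omega\}.$$
This set is symmetric and $\Omega$-invariant, contains $1$, and consists of commutators. The next two lemmas are close to [AM1, §3].

**Lemma 2.1.** (i) *Let $\Omega$ be an open subgroup of $G(K_v)$. For $\gamma$ in a fixed compact set, $\mathcal C_\Omega(\gamma)^{\dim G}$ contains the ball about $1$ of radius $c\|\mathrm{Ad}\,\gamma-1\|$, where $c>0$ does not depend on $\gamma$.*

(ii) *If $G$ is $K_v$-isotropic, there is $m$ such that $\mathcal C_{G(K_v)}(\gamma)^m=G(K_v)$ for all noncentral $\gamma$.*

(iii) *There is $m$ such that, for almost all $v$ and all noncentral $\gamma\in G(\mathcal O_v)$, the set $\mathcal C_{G(\mathcal O_v)}(\gamma)^m$ contains $G(\mathcal O_v,\mathfrak p_v^k)$. Here $k=k_v(\gamma)$ is maximal with $\mathrm{Ad}\,\gamma\equiv1\bmod\mathfrak p_v^k$.*

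*Proof.* (i) Let $\varepsilon=\|\mathrm{Ad}\,\gamma-1\|>0$. For $\Omega$-conjugates $\gamma_1,\dots,\gamma_{\dim G}$ of $\gamma$, the map $(g_i)\mapsto\prod[\gamma_i,g_i]$ has differential $(\xi_i)\mapsto\sum(\mathrm{Ad}\,\gamma_i-1)\xi_i$ at the identity. The group $\Omega$ is irreducible on the Lie algebra $\mathfrak g$, and the unit sphere of $\mathrm{End}\,\mathfrak g$ is compact. Hence the conjugating elements can be chosen from a fixed finite set so that the differential has a right inverse of norm $O(1/\varepsilon)$. The map depends analytically on $\mathrm{Ad}\,\gamma$ and is constant when $\mathrm{Ad}\,\gamma=1$, so its Taylor series is $O(\varepsilon)$. Now apply the inverse function theorem.

(ii) By (i), the invariant set $\mathcal C_{G(K_v)}(\gamma)^{\dim G}$ is a neighborhood of $1$, so it contains all unipotent elements. By Baire's theorem, each compact set consists of products of boundedly many unipotent elements. So does a subgroup of finite index in a maximal split torus, as one sees from the copies of $\mathrm{SL}_2$ attached to the roots. The Cartan decomposition finishes the proof.

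(iii) For almost all $v$, the Lie algebra over the residue field $\mathbb F_v$ is irreducible under $G(\mathbb F_v)$. The argument of (i) and Hensel's lemma then give $G(\mathcal O_v,\mathfrak p_v^{k+1})$. It remains to cover $G(\mathcal O_v,\mathfrak p_v^k)/G(\mathcal O_v,\mathfrak p_v^{k+1})$. For $k=0$ this is a quasisimple group of bounded rank and with bounded center, and its noncentral classes have bounded width [LL]. For $k>0$ it is $\mathfrak g(\mathbb F_v)$, which in large characteristic is the sum of $4\dim G$ copies of any nonzero adjoint orbit [AM1, §3.2]. ∎

In particular, every $G(K_v)$ is perfect of finite commutator width, and almost all $G(\mathcal O_v)$ are perfect of uniformly bounded commutator width. Part (i) holds for any absolutely almost simple group.

**Definition.** Let $\Delta_1\subset\Delta$ be congruence subgroups, and let $U_1$ be the closure of $\Delta_1$ in $G(\mathbb A(S))$. A subset $Y\subset\Delta$ is *thick, of level $\Delta_1$*, if it is symmetric, contains $1$, is invariant under conjugation by $\Delta$, and has the following property. For every $v\in S$ with $G(K_v)$ noncompact, the closure of $Y$ in $G(\mathbb A(\{v\}))$ contains $\prod_{w\in S\setminus\{v\}}G(K_w)\times U_1$.

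For noncentral $\gamma$, let $\ell(\gamma)$ be the least positive integer that is $\geqslant\|\mathrm{Ad}\,\gamma-1\|_v^{-1}$ whenever $G(K_v)$ is compact. The norm here is the operator norm for an invariant inner product.

**Lemma 2.2.** *There is $m_0=m_0(G,S)$ such that $\mathcal C_\Delta(\gamma)^{m_0\ell(\gamma)}$ is thick for every congruence subgroup $\Delta$ and every noncentral $\gamma\in\Delta$. If $\Xi$ is the normal closure of $\gamma$ in $\Delta$, the level $\Delta_1$ can be chosen so that $[\Xi:\Xi\cap\Delta_1]$ is bounded in terms of $\Delta$ alone.*

*Proof.* The closure of $\Delta$ contains a product $\prod_{w\notin S}U_w$ of open subgroups. By strong approximation we may choose the conjugating elements independently at the places $w\ne v$.

At the noncompact places of $S$ use Lemma 2.1(ii). At the compact ones use (i), noting that a product of $O(1/\varepsilon)$ balls of radius $\varepsilon$ fills the connected group $G(K_w)$. At the places outside $S\cup\Sigma$, for a finite set $\Sigma$ depending on $\Delta$, use (iii). At the places of $\Sigma$ use (i). Since $k_w(\gamma)=0$ for almost all $w$, we obtain an open subgroup $U_1$.

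Modulo $\prod_{w\notin S\cup\Sigma}G(\mathcal O_w,\mathfrak p_w^{k_w(\gamma)})$, the element $\gamma$ is central of order dividing $|Z(G)|$. For $w\in\Sigma$, take a $\Delta$-invariant ultrametric norm on $\mathfrak g$. Then $\Xi$ lies in the subgroup of the closure of $\Delta$ in $G(K_w)$ defined by $\|\mathrm{Ad}\,g-1\|\leqslant\|\mathrm{Ad}\,\gamma-1\|$. The ball given by (i) has bounded index in this subgroup. ∎

**Ultrapowers.** Fix a nonprincipal ultrafilter on $\mathbb N$ and put $F={}^*K$. In arguments over $F$, all places, sets of places, adeles, neighborhoods, compact open subgroups, congruence subgroups and thick sets are internal, and we omit the stars. Thus a finite set of places may have nonstandard cardinality. The arithmetic theorems quoted above apply by transfer.

On the other hand, generated subgroups, commutator subgroups, homomorphisms, homology, and finiteness of a group or of an index keep their ordinary meaning. We call a subgroup of $G(F)$ *large* if it contains a thick set.

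**Lemma 2.3.** *Congruence subgroups of $G(F)$ and their commutator subgroups are large. The class of large subgroups is stable under $\mathbf U(F)$ and under finite intersections.*

*Proof.* By Lemma 2.2, a subgroup normalized by a congruence subgroup $\Delta$ is large if it contains a noncentral $\gamma\in\Delta$ with $\ell(\gamma)$ finite. Strong approximation provides a commutator $\gamma$ of this kind, which gives the first assertion. Stability under $\mathbf U(F)$ is clear.

Let $Y_1,Y_2$ be thick, and let $\Delta$ normalize both. By thickness there are $\gamma_i\in Y_i\cap\Delta$ such that $\gamma=[\gamma_1,\gamma_2]$ is noncentral and is close to a standard noncentral element at each compact place. Then $\gamma\in\langle Y_1\rangle\cap\langle Y_2\rangle$ and $\ell(\gamma)$ is finite. ∎

## 3. Centrality

In this section $G$ satisfies (a), (b) or (c), with $n\geqslant3$ and $\mathrm{rk}_S\,G\geqslant2$. If $G$ has rank at least two at some place of $S$, let $v_0=v_1$ be such a place. Otherwise let $v_0\ne v_1$ be places of $S$ at which the rank is one.

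Subscripts denote pointwise stabilizers. A vector $z$ is *anisotropic* if $h(z,z)\neq0$, and *admissible* if moreover $G_z$ is isotropic at $v_0$ and at $v_1$. This is a nonempty open condition at these two places, so $V$ has a basis of admissible vectors.

**Proposition 3.1.** *If $Y\subset\Delta$ is thick of level $\Delta_1$ and $z$ is admissible, then $\Delta_1\subset Y^7\Delta_z$.*

This is a uniform version of Kneser's theorem [Kn], and it is proved in the Appendix. For $d=1$, $n\geqslant7$ and $v_0=v_1$, a statement of this kind is in [AM1].

A *quasi-reflection* along an anisotropic vector $u$ is an isometry that fixes $u^\perp$ pointwise. The *reflection* along $u$ is the one that sends $u$ to $-u$. We take $h$ to be linear in the second variable.

**Lemma 3.2.** *Let $u_1,\dots,u_n$ be a basis of anisotropic vectors, with reflections $r_1,\dots,r_n$, and let $W$ be a nonempty finite set of places. Every $g\in\mathbf U(K)$ close to $1$ at $W$ can be written as*
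$$g=\rho_1\cdots\rho_n\,r_n\cdots r_1,$$
*where $\rho_i\in\mathbf U(K)$ is a quasi-reflection along a vector $u_i'$, and $(u_i',\rho_i)\to(u_i,r_i)$ as $g\to1$.*

*Proof.* Let $(f_i)$ be the dual basis and $g_1=gr_1\cdots r_n$. The vector $u=g_1f_1-f_1$ is close to $r_1f_1-f_1\in K^\times u_1$. Since $h(u,u)=-h(u,f_1)-h(f_1,u)$, the formula
$$\rho_1(x)=x+u\,h(u,f_1)^{-1}h(u,x)$$
defines a quasi-reflection. It is close to $r_1$ and sends $f_1$ to $g_1f_1$. So $\rho_1^{-1}g_1$ fixes $f_1$ and is close to $r_2\cdots r_n$. Repeat with $f_2,\dots,f_n$; each new vector $u$ is orthogonal to the $f_i$ already fixed. ∎

**Proposition 3.3.** *Let $N\subset G(F)$ be large. Let $r\in G(F)$, or let $r\in\mathbf U(F)$ if $d>1$. Then $[r,\Delta']\subset N$ for some congruence subgroup $\Delta'$.*

*Proof.* The group $\mathbf U(F)$ acts on $G(F)$, also for $d=1$, and we write $[r,g]=r(g)g^{-1}$. Let $\mathcal Z$ be the set of $r\in\mathbf U(F)$ for which the conclusion holds for every large $N$. By Lemma 2.3, $\mathcal Z$ is a normal subgroup.

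Let $r$ be a quasi-reflection along an admissible vector $z$ over $F$. Then $r$ centralizes $G_z$. The large subgroup $N\cap r^{-1}(N)$ contains a thick set, of level $\Delta_1$ say. By Proposition 3.1, any $g\in\Delta_1$ equals $kg'$ with $k\in N\cap r^{-1}(N)$ and $g'\in G_z(F)$. Hence $[r,g]=r(k)k^{-1}\in N$, and so $r\in\mathcal Z$.

By Lemma 3.2 for an admissible basis, the preimage of $\mathcal Z$ in $G(F)$ contains all elements close to $1$ at $v_0$ and $v_1$. This preimage is normal and noncentral, so it is also dense at these places, by Lemma 2.1(ii) and weak approximation. It therefore equals $G(F)$. For $d>1$, the group $\mathbf U(F)$ is generated by $G(F)$ and the quasi-reflections along one admissible vector. ∎

## 4. The semi-local case

In this section $W$ is a nonempty finite set of nonarchimedean places of $F$, and the subscript $W$ denotes a product over $W$.

The first lemma uses the device of [PR2, Proposition 3.2]: an element is moved within its coset so as to change its centralizer. The norm equation in the proof comes from the work of Platonov and Rapinchuk on the commutator subgroup of $\mathrm{SL}_1$ (see [PlR, §9.2]).

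**Lemma 4.1.** *Let $B$ be a quaternion $K$-algebra that splits at the nonarchimedean places outside $W$, and let $H=\mathrm{SL}_1(B)$. Let $\widetilde\Omega\subset B_W^\times$ be a compact open subgroup, and $\Lambda=H(F)\cap\widetilde\Omega$. Then $[\Lambda,\Lambda]$ contains all elements of $H(F)$ that are sufficiently close to $1$ at $W$.*

*Proof.* Let $x\in\Lambda$ be regular semisimple. Let $y\in B_F^\times\cap\widetilde\Omega$ be such that $\mu=\mathrm{Nrd}\,y$ has a scalar square root in $\widetilde\Omega$. We first show that $[y,x]\in[\Lambda,\Lambda]$.

The finitely many places at which $\mu$ is not a norm from $F[x]$ lie outside $W$. They are not real ramified places of $B$, since $\mu>0$ there. So $B$ splits at all of them. Every element of $\mathrm{SL}_2$ over a field of characteristic zero is a product of four commutators. By weak approximation there is therefore a regular semisimple $x'\in x[\Lambda,\Lambda]$ such that $F[x']$ splits at these places. The equation
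$$\mathrm{Nrd}(a)=\mu\,\mathrm{Nrd}(a'^{-1}),\qquad a\in F[x]^\times,\quad a'\in F[x']^\times,$$
is now solvable everywhere locally, and at $W$ it has the solution $(\sqrt\mu,1)$. It is a quadratic equation in $(a,a'^{-1})$, so it has a global solution with $a,a'\in\widetilde\Omega$. Then $y\in\Lambda a'a$. Both $a$ and $a'$ normalize $\Lambda$ and fix the class of $x$ in $\Lambda/[\Lambda,\Lambda]$. Hence so does $y$.

Now fix $x_0,y_0\in\Lambda$ such that $x_0-\bar x_0$ and $g_0-1$ are invertible, where $g_0=[y_0,x_0]$. Let $g\in H(F)$ be close to $g_0$. On the hyperplane $\mathrm{Trd}((g-1)x)=0$, the reduced norm is similar to the norm form on pure quaternions. It represents $1$ at the places where $B$ splits and at the real ramified places. At $W$ it represents $1$ by a vector close to $x_0$. So the hyperplane contains some $x\in H(F)$ close to $x_0$.

Since $gx$ and $x$ have the same trace and norm, the element
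$$y=(gxy_0-y_0\bar x)(x-\bar x)^{-1}$$
satisfies $gxy=yx$, and it is close to $y_0$. Thus $g=[y,x]\in[\Lambda,\Lambda]$ for all $g$ close to $g_0$. The lemma follows. ∎

**Proposition 4.2.** *Let $d>1$, let $U_W\subset G_W$ be a compact open subgroup, and let $\chi$ be a homomorphism of $\Lambda=G(F)\cap U_W$ to an abelian group. Suppose that for each $r\in\mathbf U(F)$ we have $\chi(rgr^{-1})=\chi(g)$ for all $g$ close to $1$ at $W$. Then $\chi(g)=1$ for all $g$ close to $1$ at $W$.*

*Proof.* We may assume that $U_W=\widetilde U\cap G_W$ for a compact open subgroup $\widetilde U\subset\mathbf U_W$. By Lemma 2.1(i) there is an open subgroup $\Omega\subset U_W$, normal in $\widetilde U$, whose elements are products of $\dim G$ commutators of $U_W$.

Let $W'$ be obtained from $W$ by adding a standard finite set of places, possibly archimedean. By weak approximation, each element of $\Lambda\cap\Omega$ is a product of boundedly many commutators of $\Lambda$ and an element arbitrarily close to $1$ at $W'$. Hence:

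(4.1) *A homomorphism of $\Lambda$ to an abelian group that is trivial near $1$ at $W'$ is trivial on $\Lambda\cap\Omega$.*

Apply this with $W'=W$ to $g\mapsto\chi([\epsilon,g])$, where $\epsilon\in\widetilde\Lambda=\mathbf U(F)\cap\widetilde U$. We find that $M=\ker\chi\cap\Omega$ is normal in $\widetilde\Lambda$, and that $\Lambda\cap\Omega$ is central modulo $M$.

Fix a standard orthogonal basis $u_1,\dots,u_n$. If $d=4$, put $\Pi_i=u_iD$. If $d=2$, put $\Pi_i=u_0D+u_iD$, where $u_0$ is a standard anisotropic vector making all these planes nondegenerate. In both cases $\dim_K\Pi_i=4$, and $\mathrm{SU}(\Pi_i)=\mathrm{SL}_1(B_i)$ for a quaternion algebra $B_i$. Let $W'$ consist of $W$, the archimedean places, and the places ramified in some $B_i$. By (4.1), it suffices to show that every $g\in G(F)$ close enough to $1$ at $W'$ lies in $M$.

Apply Lemma 3.2 and replace $\rho_i$ by its conjugate under $r_1\cdots r_{i-1}$. This gives $g=\prod(\rho_ir_i)$, where $\rho_i$ is close to $r_i$ and is a quasi-reflection along a vector $u_i'$ close to $u_i$.

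A quaternary quadratic form is universal at every nonarchimedean place. Hence there is $u_i''\in\Pi_i\otimes F$, close to $u_i$, with $h(u_i'',u_i'')=h(u_i',u_i')$. By Witt's theorem and weak approximation in the stabilizer of $u_i''$, there is $k\in G(F)$ close to $1$ with $ku_i''=u_i'$. Then $k^{-1}\rho_ik=\epsilon_ir_i$, where $\epsilon_i\in\mathbf U(\Pi_i)(F)$ is close to $1$. By the hypothesis for $r_i$,
$$\rho_ir_i=k\epsilon_i(r_ik^{-1}r_i)\equiv k\epsilon_ik^{-1}\equiv\epsilon_i\pmod M .$$

By Lemma 4.1, the elements of $\mathrm{SU}(\Pi_i)(F)$ close to $1$ lie in $M$. This settles the case $d=4$. For $d=2$, it shows that $\epsilon_i$ is congruent to the quasi-reflection along $u_0$ with the same determinant. The product of these quasi-reflections is $1$, because $\det g=1$. ∎

## 5. Commuting lifts and approximation in tori: proof of Theorem C

Let $\chi\colon\Delta\to A$ be as in Theorem C, and let $U$ be the closure of $\Delta$. We first construct a central extension
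$$1\to A\to E\to G(\mathbb A(S))\to1,$$
which is a version of the discrete metaplectic extension of [AM2].

For $x\in G(\mathbb A(S))$, consider the germs at $x$ of $A$-valued functions $f$ on $G(F)$ such that $f(g\delta)=f(g)\chi(\delta)$ whenever $g$ and $g\delta$ are close to $x$. By strong approximation they form an $A$-torsor. Let $E$ be the set of all such pairs $(x,f)$. Put $(x,f)(x',f')=(xx',f'')$, where $f''(gg')=f(g)f'(g')$ for $g$ close to $x$ and $g'$ close to $x'$. This is well defined, because $\chi(g'^{-1}\delta g')=\chi(\delta)$ for $\delta$ close to $1$, uniformly for $g'$ in a coset of $\Delta$.

The extension has a splitting $s$ over $G(F)$, given by the germ with $f(g)=1$. It also has a splitting $\sigma$ over $U$, given by the germs of $\chi$. They satisfy
$$\sigma(\delta)=s(\delta)\chi(\delta)\qquad(\delta\in\Delta).\tag{5.1}$$
The group $\mathbf U(F)$ acts on $E$, trivially on $A$ and compatibly with $s$. If $\alpha$ is one of these automorphisms, the hypothesis on $\chi$ gives
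$$\alpha(\sigma(u))=\sigma(\alpha(u))\qquad\text{for all $u$ close to $1$}.\tag{5.2}$$
Since $E=s(G(F))\sigma(U)A$, the same holds for every inner automorphism $\alpha$ of $E$.

Next we choose two $K$-subgroups $H,H'$ of $G$. Fix $v\in S$ at which $G$ is isotropic.

* If $d=2$, let $H=H'=\mathrm{SU}(\Pi)$, for a nondegenerate plane $\Pi$ such that this group is $K_v$-isotropic.
* If $d=4$, let $H=\mathrm{SU}(uD)$ for an anisotropic $u$. If $D$ splits at $v$, let $H'=H$. Otherwise choose orthogonal anisotropic vectors $u_1,u_2$ with $-h(u_1,u_1)/h(u_2,u_2)\in K_v^{\times2}$ and a quadratic subfield $L_0\subset D$, and let $H'=\mathrm{SU}(u_1L_0+u_2L_0)$.

Each of $H,H'$ is $\mathrm{SL}_1(B)$ for a quaternion algebra $B$, and $H'$ is $K_v$-isotropic.

Shrinking $U$, choose a nonempty finite set $W$, disjoint from $S$, such that $U=U_W\times\prod_{w\notin S\cup W}G(\mathcal O_w)$. Call the places outside $S\cup W$ *good*. We may assume that at the good places the residue characteristic exceeds $3$, the group $G$ is quasi-split, and Lemma 2.1(iii) applies. We may also assume that a fixed order in each of the two algebras becomes $M_2(\mathcal O_w)$ there, with $\mathrm{SL}_2(\mathcal O_w)\subset G(\mathcal O_w)$.

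Put $R=\mathbb A(S\cup W)$. For a finite set $P$ of good places, let $F_P$ be the product of the completions at $P$, and let $\mathcal O^P$ be the product of the $\mathcal O_w$ over the other good places. Then $R$ is the directed union of the rings $F_P\times\mathcal O^P$. The groups $G(\mathcal O^P)$ and $\mathrm{SL}_2(\mathcal O^P)$ are perfect.

For a perfect group $X$, write $\pi_1(X)=H_2(X,\mathbb Z)$ for the kernel of its universal central extension. We need the following facts about a field $k$ of characteristic zero.

* $\pi_1(\mathrm{SL}_2(k))$ is generated by the Steinberg symbols [Mat]. It maps onto $K_2(k)$ with kernel $I^3(k)$, the cube of the fundamental ideal of the Witt ring [Su, §6].
* If $G_k$ is quasi-split with reduced relative root system, the subgroup $\mathrm{SL}_2$ attached to a long root induces a surjection onto $\pi_1(G(k))$ ([Mat] in the split case, [De] in general).

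**Lemma 5.1.** *The groups $G(F_P)$ and $\mathrm{SL}_2(F_P)$ are perfect. The group $\pi_1(\mathrm{SL}_2(F_P))$ is generated by Steinberg symbols, and $\mathrm{GL}_2(F_P)$ acts on it trivially. The map $\pi_1(H(F_P))\to\pi_1(G(F_P))$ is onto, and the cokernel of the corresponding map for $H'$ is killed by $4$.*

*Proof.* The ring $F_P$ is von Neumann regular. So each residue field $k=F_P/\mathfrak m$ is the direct limit of the rings $eF_P$, where $e\notin\mathfrak m$ runs over idempotents. An identity that holds over $k$ holds over some such $eF_P$. Any family of idempotents obtained in this way, one for each $\mathfrak m$, is refined by a finite partition of $1$. Hence perfectness follows from the case of fields.

By the Künneth formula, $\pi_1$ takes a finite partition of $1$ to a direct sum. Homology also commutes with direct limits. So each remaining assertion may likewise be checked over the fields $k$.

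Every quadratic form in five variables over $k$ is isotropic, as this holds over nonarchimedean local fields. Thus $I^3(k)=0$ and $\pi_1(\mathrm{SL}_2(k))=K_2(k)$, on which $\mathrm{GL}_2(k)$ acts trivially. The group $G_k$ is quasi-split with reduced relative root system, and $H_k$ is the $\mathrm{SL}_2$ of a long root. This gives the surjectivity.

If $H'\ne H$, then $G_k=\mathrm{Sp}_{2n}$, and a coroot $\lambda$ of $H'_k$ is conjugate to the product of the coroots of two commuting long root subgroups $\mathrm{SL}_2$. The commutator of lifts of $\lambda(a)$ and $\lambda(b)$ is therefore $\{a,b\}^2\{a,b\}^2$. ∎

Suppose that two subgroups of $G(\mathbb A(S))$ commute and that one of them is perfect. Then their preimages in $E$ commute, because the commutator pairing is bimultiplicative [PR2, Corollary 2.7]. This applies in particular to $G_W$ and $G(R)$.

Let $J=\mathrm{SL}_1(B)$ be either $H$ or $H'$. Let $E_J$ be the commutator subgroup of the preimage of $J(R)=\mathrm{SL}_2(R)$, and put $A_J=A\cap E_J$. This is the image in $A$ of
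$$\pi_1(J(R))=\varinjlim\ \pi_1(J(F_P))\times\pi_1(J(\mathcal O^P)),$$
and the second factors map trivially because $\sigma$ is a splitting. The same description applies to $G$. So Lemma 5.1 gives:

(5.3) *The image of $\pi_1(G(R))$ in $A$ is $A_H$, and $A_H^4\subset A_{H'}$.*

It also shows that conjugation by $b\in\mathrm{GL}_2(R)$ lifts to an automorphism of $E_J$ that is trivial on $A_J$. The lift is unique since $E_J$ is perfect. If $b$ commutes with $t\in\mathrm{SL}_2(R)$ and $\tilde t\in E_J$ is a lift of $t$, put
$$\langle t,b\rangle=b(\tilde t)\,\tilde t^{-1}\in A_J$$
(cf. the use of commutators in [PR1]).

This pairing is multiplicative in each variable, invariant under simultaneous conjugation, and trivial for scalar $b$. For a partition of the good places into a standard finite number of parts, it is the product of the contributions of the parts. A part on which both $t$ and $b$ lie in $\mathrm{GL}_2(\mathcal O_w)$ contributes $1$, because a splitting over a perfect group is unique.

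For $a,b\in F_P^\times$, put
$$c_P(a,b)=\langle\mathrm{diag}(a,a^{-1}),\mathrm{diag}(b,1)\rangle .$$
Conjugation by $\mathrm{diag}(b,1)$ sends Steinberg's element $h_\alpha(a)$ to $h_\alpha(ab)h_\alpha(b)^{-1}$. Hence $c_P(a,b)$ is the image of the inverse of the Steinberg symbol, and these elements generate $A_J$.

Fix a compact open subgroup $\widetilde\Omega\subset B_W^\times$ with $\widetilde\Omega\cap J_W\subset U_W$. Let $W'$ be the union of $W$ and the nonarchimedean places ramified in $B$.

**Lemma 5.2.** (i) *Let $t\in\mathrm{SL}_2(F_P)$ and $b\in\mathrm{GL}_2(F_P)$ commute. If one of them is fixed and the other is close enough to $1$, then $\langle t,b\rangle=1$.*

(ii) *There is an open subgroup $\Omega_0\subset J_{W'}$ with the following property. If $t\in J(F)\cap\Omega_0$ commutes with $b\in B_F^\times$, and $b\in F^\times\widetilde\Omega$ at $W$, then $\langle t,b\rangle=1$.*

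*Proof.* (i) For fixed $b$, the homomorphisms $u\mapsto b(\sigma(u))$ and $u\mapsto\sigma(bub^{-1})$ are defined on an open subgroup and agree on its commutators. By Lemma 2.1(i) they agree near $1$. For fixed $t$, an element $b$ close to $1$ is a scalar times some $u\in\mathrm{SL}_2(F_P)$ close to $1$. Then $\langle t,b\rangle=[\sigma(u),\tilde t]=1$ by (5.2).

(ii) Let $\Lambda=J(F)\cap\widetilde\Omega$. By Lemma 4.1 for $W'$, we can choose $\Omega_0$ with $J(F)\cap\Omega_0\subset[\Lambda,\Lambda]$. For $g\in\Lambda$, write $s(g)=\sigma(g_W)\hat g$, so that $\hat g$ lifts the component of $g$ in $J(R)$. Since the preimages of $G_W$ and $G(R)$ commute, $g\mapsto\hat g$ is a homomorphism. The element $b$ normalizes $\Lambda$, and commutators do not depend on the choice of lifts. Therefore $b(\hat t)=\widehat{btb^{-1}}$ for all $t\in[\Lambda,\Lambda]$. ∎

For a good place $q$ with uniformizer $\pi_q$, put $C_q=c_q(\mathcal O_q^\times,\pi_q)$. The symbol of two units is trivial. For a unit $x$, the relation $c_q(1-\pi_qx,\pi_qx)=1$ therefore gives $c_q(1-\pi_qx,\pi_q)=1$. The elements $1-\pi_qx$ generate $1+\mathfrak p_q$. So $c_q(u,\pi_q)$ depends only on the residue of the unit $u$.

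The next two lemmas play the roles of the generation and exponent conditions in the work of Carter, Keller and Paige (see [Mo]). The comparison of two primes in the second one goes back to [BMS] and [CK].

**Lemma 5.3.** *Every finitely generated subgroup of $A_J$ lies in some $C_q$, and $q$ can be taken outside any given finite set.*

*Proof.* First consider elements $c_P(a_1,b_0),\dots,c_P(a_k,b_0)$ with the same second argument. By weak approximation, choose a quadratic subfield $L\subset B_F$ that splits at $P$, and identify $L\otimes F_P$ with $F_P\times F_P$. This algebra is conjugate to the diagonal one. Choose $t_j\in L$ of norm one, lying in $\Omega_0$ and close to $(a_j,a_j^{-1})$ at $P$.

Let $P'\supset P$ be a finite set of good places outside which the $t_j$ are integral and the maximal order of $L$ lies in $M_2(\mathcal O_w)$. By Dirichlet's theorem there is $b\in L^\times$ such that:

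* $b$ is close to $(b_0,1)$ at $P$, and close to $1$ at $W\cup(P'\setminus P)$;
* $b$ is a unit at all primes of $L$ outside $S\cup W\cup P'$ except for one prime $\mathfrak Q$, where it is a uniformizer;
* $\mathfrak Q$ lies over a place $q$ that splits in $L$ and avoids the given finite set.

Lemma 5.2 gives $1=\langle t_j,b\rangle=c_P(a_j,b_0)\,c_q((t_j)_{\mathfrak Q},\pi_q)$. So all the given elements lie in $C_q$.

In particular, any $k$ of the generators of $A_J$ can be written as $c_{q_j}(u_j,\pi_{q_j})$ with distinct $q_j$. Now take $P=\{q_1,\dots,q_k\}$ and $b_0=(\pi_{q_j})_j$, and let $a_j$ be $u_j$ at $q_j$ and $1$ elsewhere. Apply the first part again. ∎

**Lemma 5.4.** *Let $\kappa=2[K:\mathbb Q]$. The group $A_{H'}$ is killed by $(4\kappa)!$.*

*Proof.* Take $J=H'$. By Lemma 5.3 it suffices to treat $c_q(u,\pi_q)$, and we may assume that $u^2\not\equiv1\bmod\mathfrak p_q$. Consider the homomorphism
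$$\varphi\colon{}^*\mathbb Z\to A,\qquad\varphi(i)=c_q(u^i,\pi_q).$$
It is trivial on $M\cdot{}^*\mathbb Z$, where $M=\mathrm Nq-1$ and $\mathrm N$ denotes the absolute norm.

By strong approximation for $H'$, there is $t\in H'(F)\cap\Omega_0$ that is integral at all good places and congruent to $\mathrm{diag}(u,u^{-1})$ at $q$. A condition at one more place ensures that $L=F[t]$ is a field. Every power $t^i$, $i\in{}^*\mathbb Z$, again lies in $\Omega_0$ and is integral at the good places. The place $q$ splits in $L$, and $t\equiv u$ modulo a prime $\mathfrak Q$ over $q$. Let $P'$ be the set of good places dividing the discriminant of $t$. Then $q\notin P'$.

Choose a positive $j\in{}^*\mathbb Z$, prime to the places of $W\cup P'\cup\{q\}$, such that $j\equiv5\bmod8$ and $j$ is a primitive root modulo $p^2$ for each odd prime $p\mid M$. Every prime power dividing both $M$ and $j^\kappa-1$ is then at most $4\kappa$. Hence $\gcd(M,j^\kappa-1)$ divides $(4\kappa)!$.

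By Dirichlet's theorem we can write $j\mathfrak Q=(b')\mathfrak Q_1$. Here $\mathfrak Q_1$ is a prime over a split good place $q_1\notin P'\cup\{q\}$, and $b'\in L^\times$ is totally positive, congruent to $1$ modulo $M$, and close to $1$ at $W\cup P'$. Taking absolute norms, we get
$$\mathrm Nq_1\equiv j^\kappa\pmod M.$$

The element $b=b'/j$ has divisor $\mathfrak Q\mathfrak Q_1^{-1}$. At $P'$ it is a scalar times an element of $\mathrm{GL}_2(\mathcal O_w)$. At the other good places different from $q$ and $q_1$, it lies in $\mathcal O_w[t]^\times$. So only $q$ and $q_1$ contribute to $\langle t^i,b\rangle$, and Lemma 5.2(ii) gives
$$\varphi(i)=c_{q_1}\big((t^i)_{\mathfrak Q_1},\pi_{q_1}\big)\qquad\text{for all }i\in{}^*\mathbb Z .$$
Thus $\varphi$ is also trivial on $(\mathrm Nq_1-1)\cdot{}^*\mathbb Z$. By Bézout's identity in ${}^*\mathbb Z$, it is trivial on the multiples of $\gcd(M,j^\kappa-1)$. Hence $\varphi(1)^{(4\kappa)!}=1$. ∎

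*Proof of Theorem C.* By (5.3) and Lemma 5.4, $A_H$ is killed by $m=4\cdot(4\kappa)!$. For $q\nmid m$, the group $\mathcal O_q^\times/\mathcal O_q^{\times m}$ has order at most $m$. So Lemma 5.3 for $J=H$ shows that $|A_H|\leqslant m$.

Replace $A$ by $A/A_H$. We must then show that $\chi$ is trivial on a congruence subgroup. By (5.3), $E$ now has a splitting $\tau$ over the perfect group $G(R)$. By uniqueness of splittings over perfect groups, $\tau$ is $\mathbf U(F)$-equivariant and agrees with $\sigma$ on $G(\mathcal O^\varnothing)$. Its image commutes with $\sigma(U_W)$. Therefore
$$\chi'(g)=\sigma(g_W)\,\tau(g_R)\,s(g)^{-1}$$
defines a homomorphism $G(F)\cap U_W\to A$. It extends $\chi$ by (5.1), and it satisfies the hypothesis of Proposition 4.2 by (5.2). That proposition completes the proof. ∎

## 6. Proof of Theorems A and B

Let $G$ satisfy (a), (b) or (c), with $\mathrm{rk}_S\,G\geqslant2$. The groups with $(d,n)=(1,5)$ are the same as those with $(d,n)=(4,2)$. For them we use the first description in Proposition 3.3 and the second, in which $\mathbf U=G$, in Theorem C.

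**Proposition 6.1.** *If $Y\subset\Delta\subset G(F)$ is thick of level $\Delta_1$, then $\langle Y\rangle\cap\Delta_1$ has finite index in $\Delta_1$.*

*Proof.* The group $N=\langle Y\rangle$ is normal in $\Delta$. By thickness, $\Delta_1\subset N\Delta'$ for every congruence subgroup $\Delta'\subset\Delta_1$. Proposition 3.3 therefore gives $[\Delta,\Delta_1]\subset N$, so $A=\Delta_1/(N\cap\Delta_1)$ is abelian. The projection $\chi\colon\Delta_1\to A$ maps every such $\Delta'$ onto $A$.

Suppose that $d=4$, or that $(d,n)=(1,5)$, or that $d=2$ and $n$ is even. Then $\chi$ satisfies the hypothesis of Theorem C, by Proposition 3.3. So $A$ is finite.

There remain the cases $d=1$, $n\geqslant6$ and $d=2$, $n\geqslant5$ odd, where we use induction on $n$. Choose a standard admissible $z$ with $\mathrm{rk}_S\,G_z\geqslant2$. It exists by weak approximation: locally, take $z$ orthogonal to two hyperbolic planes at $v_0=v_1$, or to one at each of $v_0\ne v_1$.

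The group $N\cap G_z(F)$ contains the commutator subgroup of $\Delta_1\cap G_z(F)$, so it is large in $G_z(F)$. By induction, $\chi(\Delta'_z)$ is finite for some congruence subgroup $\Delta'\subset\Delta_1$. Proposition 3.1, applied to a thick subset of the large group $N\cap\Delta'$, gives a congruence subgroup contained in $(N\cap\Delta')\Delta'_z$. Hence $A=\chi(\Delta_z')$ is finite. ∎

We now return to the field $K$.

**Corollary 6.2.** *There is $k=k(G,S)$ such that, for every thick set $Y\subset G(K)$ of level $\Delta_1$, the set $Y^k$ contains a subgroup of index at most $k$ in $\Delta_1$.*

*Proof.* Otherwise choose a counterexample for each $k$, and let $(Y,\Delta_1)$ be their ultraproduct. Let $g_1,\dots,g_l$ represent the cosets of $\langle Y\rangle\cap\Delta_1$ in $\Delta_1$. The internal sets $\bigcup_jg_j(Y^k\cap\Delta_1)$, $k\in\mathbb N$, increase and cover $\Delta_1$. By countable saturation one of them equals $\Delta_1$. For that $k$, the set $Y^k\cap\Delta_1$ is a subgroup of index $l$. By Łoś's theorem the same holds for almost all of the counterexamples, a contradiction. ∎

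*Proof of Theorem A.* Central elements have width at most $|Z(G)|$. Let $\gamma\in\Gamma$ be noncentral, with normal closure $\Xi$. By Lemma 2.2 and Corollary 6.2, the set $\mathrm{gcl}_\Gamma(\gamma)^{2km_0\ell(\gamma)}$ contains a subgroup whose index in $\Xi$ is at most a constant $C_0(\Gamma)$. Every coset of this subgroup in $\Xi$ meets $\mathrm{gcl}_\Gamma(\gamma)^{C_0}$. Hence
$$\mathrm{wid}_\Gamma(\gamma)\leqslant2km_0\,\ell(\gamma)+C_0 .$$
On a compact $G(K_v)$, the function $\|\mathrm{Ad}\,g-1\|_v$ is subadditive and conjugation-invariant, and it takes the value $2$. So $\|\mathrm{Ad}\,\gamma-1\|_v^{-1}\leqslant\mathrm{wid}_{G(K_v)}(\gamma)$, and (W) follows. ∎

*Proof of Theorem B.* Let $\Lambda$ be an irreducible lattice and $\bar\Lambda$ its image in the adjoint group. By the arithmeticity theorem [Mar], $\bar\Lambda$ is commensurable with the image $\bar\Gamma$ of a congruence subgroup of a group $G$ of type $\mathsf B_l$ or $\mathsf C_l$, with $S$ the set of archimedean places. Over a number field, all such groups arise with $d=1$ or $d=4$. If $(d,n)=(4,3)$ and $D$ splits at no place of $S$, then all noncompact factors are $\mathrm{Sp}(2,1)$, which we excluded. So Theorem A applies.

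Let $1\neq\gamma\in\bar\Lambda$. By the normal subgroup theorem [Mar], its normal closure has finite index. It therefore contains a subgroup $\Theta$ that is normal and of finite index in $\bar\Gamma$. For $1\ne\gamma'\in\Theta$, the $\bar\Gamma$-class of $\gamma'$ is a finite union of $\Theta$-classes, so it lies in a power of $\mathrm{gcl}_{\bar\Lambda}(\gamma)$. By Theorem A, a further power contains a subgroup of finite index.

Thus, for every noncentral $\gamma\in\Lambda$, finitely many translates of some power of $\mathrm{gcl}_\Lambda(\gamma)$ cover $\Lambda$. This bounds every conjugation-invariant norm. It also shows that every symmetric set containing $\mathrm{gcl}_\Lambda(\gamma)$ has finite width. This applies to the values of a nontrivial word and their inverses, because $\Lambda$ contains a nonabelian free group.

For the last assertion, take $d=1$ or $d=2$, and choose $K$, $D$ and $h$ so that $G$ gives the required group (up to isogeny) at one archimedean place and is compact at all the others, of which there is at least one. Then $G$ is $K$-anisotropic, so the lattice is cocompact. ∎

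## Appendix: Proof of Proposition 3.1

We work over $K$, with full adele ring $\mathbb A$. Put $\nu(b)=b\bar b$ for $b\in D$, and let
$$a=h(z,z),\qquad X=\{x:h(x,x)=a\},\qquad\mathcal U=\prod_{v\in S}G(K_v)\times U,$$
where $U$ is the closure of $\Delta$.

A tuple of vectors is *regular* if its Gram matrix is invertible. The stabilizer of a regular pair is the simply connected group of its orthogonal complement. It has strong approximation away from any place at which it is isotropic, and it is always isotropic at $v$ if $d>1$ and $D$ splits at $v$.

If $x=kz$ and $\delta\in\Delta_x$, then $\delta z=(\delta k^{-1}\delta^{-1})kz$. Hence
$$x\in Y^jz\quad\Longrightarrow\quad\Delta_xz\subset Y^{2j}z.\tag{A.1}$$

**Lemma A.1.** *Let $(x,y)$ be a regular pair over $K$ such that $J=G_{x,y}$ is isotropic at some place of $S$.*

(i) *A rational vector in $(\mathcal U\cap G_x(\mathbb A))y$ lies in $\Delta_xy$.*

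(ii) *Let $Q=\{w\perp x,y: h(w,w)=c\}$ with $c\in K^\times$, and let $w\in Q(\mathbb A)$. If $(d,n)\ne(1,5)$, then $(\mathcal U\cap J(\mathbb A))w$ contains a rational point.*

(iii) *Let $(d,n)=(1,5)$, and let $L$ be the splitting field of the tori that stabilize the points of $Q$. Suppose that $L/K$ is ramified at a nondyadic finite place $v_2$. Let $\theta$ be a rotation of $\langle x,y\rangle^\perp$ over $K_{v_2}$ whose spinor norm is a nonsquare unit. Then the conclusion of* (ii) *holds for $w$ or for $\theta w$.*

*Proof.* (i) The transporter is a $J$-torsor with an adelic point in $\mathcal U$. Apply the Hasse principle and strong approximation.

(ii) By Hasse–Minkowski there is $w_0\in Q(K)$. Its stabilizer in $J$ is simply connected semisimple, possibly trivial. The description of $H^1$ for this group and for $J$, together with Lang's theorem, gives $w\in J(\mathbb A)Q(K)$. Finally, $J(\mathbb A)=(\mathcal U\cap J(\mathbb A))J(K)$.

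(iii) Write $w=gw_0$ with $g\in\mathrm{SO}_3(\mathbb A)$. The group $K^\times N_{L/K}(\mathbb A_L^\times)$ has index two in the ideles, and it does not contain the spinor norm of $\theta$. Replacing $w$ by $\theta w$ if necessary, we may assume that it contains the spinor norm of $g$. After multiplying $g$ by an element of the stabilizer of $w_0$, this spinor norm lies in $K^\times$. It is positive at the definite places, so it is the spinor norm of some $g_0\in\mathrm{SO}_3(K)$. Then $gg_0^{-1}$ lifts to $J(\mathbb A)$, and again $w\in J(\mathbb A)Q(K)$. ∎

**Lemma A.2.** (i) *Let $v\in\{v_0,v_1\}$, and let $(z,x)$ be regular over $K_v$. Then there is an anisotropic $e\perp z,x$ such that $G_{z,e}$ is $K_v$-isotropic.*

(ii) *Suppose $v_0=v_1$, and fix $t_0\in D$. Let $(x,y)$ be a regular pair in $X(K)$ such that $h(x,y)-t_0$ is invertible and close enough to $0$ in $D\otimes\mathbb A(\{v_0\})$. Then $G_{x,y}$ is $K_{v_0}$-isotropic.*

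*Proof.* Both parts are clear if $d>1$ and $D$ splits at the place in question. Otherwise $n\geqslant4$.

(i) Write $z^\perp=\langle b\rangle\perp\langle z,x\rangle^\perp$. Since $z^\perp$ is isotropic, it is isomorphic to $\langle b,-b\rangle\perp V'$ with $V'\neq0$. By cancellation, $\langle z,x\rangle^\perp\simeq\langle-b\rangle\perp V'$. Take $e\in V'$.

(ii) By the product formula, $\nu(h(x,y))$ is large at $v_0$. So the plane $\langle x,y\rangle$ is hyperbolic there. Its complement is isotropic, since the Witt index at $v_0$ is at least two. ∎

**Step 1: two auxiliary vectors.** We choose $x_1\in Y^2z$ and $x_2\in Yz$ with the following properties.

1. The triple $(z,x_1,x_2)$ and its three pairs are regular, and $h(z,x_1)$ is invertible. If $(d,n)=(4,3)$, then also $\nu(h(x_2,z))-\nu(h(x_2,x_1))\neq0$.
2. The groups $G_{z,x_2}$ and $G_{x_1,x_2}$ are isotropic at $v_0$. If $v_1\ne v_0$, then $G_{z,x_1}$ is isotropic at $v_1$.

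If $v_0=v_1$, use thickness to take $x_1,x_2\in Yz$ in general position and adelically close to $z$ away from $v_0$. Then Lemma A.2(ii) with $t_0=a$ gives property 2.

Let $v_0\ne v_1$, so that $(d,n)\neq(4,3)$. At $v_0$, take $e$ as in Lemma A.2(i), and a point of $X$ near $z$ that spans $\langle z,e\rangle$ together with $z$. Since $Y$ is dense in $G(K_{v_0})$, we can approximate this point by some $x_2\in Yz$.

At $v_1$, take $e'\perp z,x_2$ as in Lemma A.2(i). It is tangent at $z$ to the orbit $G_{x_2}(K_{v_1})z$. A point $x$ of this orbit that approaches $z$ in the direction $e'$ has $\langle z,x\rangle$ close to $\langle z,e'\rangle$. By strong approximation away from $v_0$, we can approximate such a point by some $x_1\in\Delta_{x_2}z$ in general position. Then $x_1\in Y^2z$ by (A.1), and $G_{x_1,x_2}\simeq G_{z,x_2}$.

In both cases, fix also a rational anisotropic $e\perp z,x_1$ with $G_{z,e}$ isotropic at $v_0$.

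Fix an order $\mathcal D\subset D$ and a lattice in $V$. Choose a finite set $\Sigma\supsetneq S$ such that at each $v\notin\Sigma$:

* the residue characteristic exceeds $3$, the order $\mathcal D_v$ is maximal and unramified, and the lattice is unimodular and contains $z,x_1,x_2,e$;
* $a$, $h(e,e)$ and all the quantities required to be invertible in property 1 are units.

We also require that the closure of $\Delta_1$ have the form $U_{1,\Sigma}\times\prod_{v\notin\Sigma}G(\mathcal O_v)$.

A vector $w$ of a unimodular $\mathcal D_v$-lattice is *primitive* if $h(w',w)=1$ for some $w'$ in the lattice. For $v\notin\Sigma$, two primitive vectors of equal length in $x_i^\perp$ are conjugate under $G_{x_i}(\mathcal O_v)$. This follows from Witt's theorem over $\mathcal D_v$ (see [Knus]). The determinant and the spinor norm can be corrected in the complement of a unimodular plane containing the vector.

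**Step 2: moving a vector into good position.** For $y\in X$, let $y^\circ\in\langle x_1,x_2\rangle$ be defined by
$$h(x_1,y^\circ)=h(x_1,y),\qquad h(x_2,y^\circ)=h(x_2,z),$$
and put $c(y)=a-h(y^\circ,y^\circ)$. Note that $c(z)\ne0$. Let $y_0\in\Delta_1z$. We claim that some $y\in\Delta_{z,e}Yy_0$ has the following properties.

* (α) $y$ is as close to $z$ as we wish at $\Sigma\setminus\{v_0\}$, and is integral outside $\Sigma$.
* (β) $c(y)\neq0$, the pair $(x_1,y)$ is regular, and $G_{x_1,y}$ is isotropic at $v_1$.
* (γ) The projection of $y$ to $x_1^\perp$ is primitive at every $v\notin\Sigma$.
* (δ) If $(d,n)=(1,5)$, then $c(y)$ has valuation one at some place $v_2\notin\Sigma$.

For (δ), note that $c(y)$ is a separable quadratic polynomial in $h(x_1,y)$. Choose $v_2\notin\Sigma$ at which it has a simple root modulo $\mathfrak p_{v_2}$. Then there is a point of $G(\mathcal O_{v_2})z$ that satisfies (γ) and (δ) at $v_2$.

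By thickness, there is $y\in Yy_0$ that satisfies (α), approximates this point when $(d,n)=(1,5)$, and has $h(e,y)$ and $h(x_1,y)-h(x_1,z)$ invertible. Then (β) holds: by Lemma A.2(ii) if $v_0=v_1$, and by closeness to $z$ at $v_1$ otherwise. Condition (γ) holds wherever $h(e,y)$ is a unit, hence at almost all places.

Let $v$ be a place where (γ) fails, and let $q$ be the order of its residue field. We work modulo $\mathfrak p_v$. For $\delta\in G_{z,e}(\mathbb F_v)$, the projection of $\delta y$ is imprimitive exactly when $\delta y\xi=x_1\eta$ for some $\xi\ne0$ and $\eta$ in $\mathcal D_v/\mathfrak p_v\mathcal D_v$. It suffices to test one $\xi$ in each minimal right ideal, and there are at most $q+1$ of these.

Pairing with $z$ shows that $\eta$ is determined by $\xi$, and $\eta\ne0$ since $a$ is a unit. So $x_1\eta$ has a nonzero component in $\langle z,e\rangle^\perp$. Every nonzero vector of that space has an orbit of size at least $(q^2-1)/2$ under $G_{z,e}(\mathbb F_v)$. The proportion of unsuitable $\delta$ is therefore at most $2/(q-1)<1$.

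By strong approximation, there is $\delta\in\Delta_{z,e}$ that is suitable at all these places and close to $1$ at $\Sigma\setminus\{v_0\}$ and at $v_2$. Since $h(e,\delta y)=h(e,y)$, the vector $\delta y$ satisfies (α)–(δ). This proves the claim.

**Step 3: local solutions.** Let $Q=\{w\perp x_1,x_2:h(w,w)=c(y)\}$. We find $w\in Q(\mathbb A)$ such that
$$y^\circ+w\ \in\ (\mathcal U\cap G_{x_2}(\mathbb A))z\ \cap\ (\mathcal U\cap G_{x_1}(\mathbb A))y.\tag{A.2}$$

*Places of $\Sigma\setminus\{v_0\}$.* The map $G_{x_1}\times G_{x_2}\to X$, $(g_1,g_2)\mapsto g_1g_2z$, is a submersion at $(1,1)$, because $(z,x_1,x_2)$ is regular. By (α), $y=g_1g_2z$ with both $g_i$ close to $1$. Take $w_v=g_2z-y^\circ$.

*The place $v_0$.* The space $\langle x_1,x_2\rangle^\perp$ is isotropic, so $Q(K_{v_0})\ne\varnothing$. If $d>1$, any point will do, by Witt's theorem. If $d=1$, Witt's theorem gives rotations with the required effect, and we must correct their spinor norms. For the rotation fixing $x_1$, move $w_{v_0}$ by a suitable rotation of the isotropic space $\langle x_1,x_2\rangle^\perp$. For the rotation fixing $x_2$, compose with a rotation of the isotropic space $\langle z,x_2\rangle^\perp$.

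*Places outside $\Sigma$.* For integral $w_v$, the projections of $y^\circ+w_v$ and of $z$ to $x_2^\perp$ have the same unit length. In view of (γ), it is therefore enough to make the projection of $y^\circ+w_v$ to $x_1^\perp$ primitive. If $(d,n)\ne(4,3)$, the lattice in $\langle x_1,x_2\rangle^\perp$ contains a hyperbolic plane, and we take $w_v$ itself primitive.

If $(d,n)=(4,3)$, the projection has two coordinates $\alpha,\beta\in M_2(\mathcal O_v)$. The first is a unit multiple of
$$h(x_2,z)-a^{-1}h(x_2,x_1)h(x_1,y),$$
and the second may be any matrix with a prescribed determinant. If $\alpha\not\equiv0$, choose $\beta$ so that the kernels of $\alpha$ and $\beta$ modulo $\mathfrak p_v$ meet trivially. If $\alpha\equiv0$, property 1 gives $\nu(h(x_1,y))\not\equiv a^2$. The projection then has unit length, so it is primitive.

**Step 4: conclusion.** Condition (A.2) is preserved by $\mathcal U\cap G_{x_1,x_2}(\mathbb A)$. When $(d,n)=(1,5)$, it is also preserved by integral rotations of $\langle x_1,x_2\rangle^\perp$ at $v_2$, since they keep $w_{v_2}$ primitive. These rotations realize all unit spinor norms, and the field $L$ is ramified at $v_2$ by (δ).

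By Lemma A.1(ii) and (iii), we may therefore take $w$ rational. By Lemma A.1(i), $y^\circ+w\in\Delta_{x_2}z\cap\Delta_{x_1}y$. Now (A.1) and the invariance of $Y$ give
$$y\in\Delta_{x_1}\Delta_{x_2}z\subset Y^6z .$$
Since $y\in\Delta_zYy_0$, it follows that $y_0\in Y^7z$. Thus $\Delta_1\subset Y^7\Delta_z$. ∎

## References

[AM1] N. Avni, C. Meiri, *On the model theory of higher rank arithmetic groups*, arXiv:2008.01793.

[AM2] N. Avni, C. Meiri, *Conjugacy width in uniform higher rank arithmetic groups of orthogonal type*, arXiv:2304.13173.

[AM3] N. Avni, C. Meiri, *Words have bounded width in $\mathrm{SL}(n,\mathbb Z)$*, arXiv:1801.03887.

[AM4] N. Avni, C. Meiri, *Bounded generation for $\mathrm{SL}_n(\Lambda)$*, arXiv:2504.15383.

[BM] M. Burger, N. Monod, *Bounded cohomology of lattices in higher rank Lie groups*, J. Eur. Math. Soc. **1** (1999), 199–235.

[BMS] H. Bass, J. Milnor, J-P. Serre, *Solution of the congruence subgroup problem for $\mathrm{SL}_n$ $(n\geqslant3)$ and $\mathrm{Sp}_{2n}$ $(n\geqslant2)$*, Publ. Math. IHES **33** (1967).

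[CK] D. Carter, G. Keller, *Bounded elementary generation of $\mathrm{SL}_n(\mathcal O)$*, Amer. J. Math. **105** (1983), 673–687.

[CRRZ] P. Corvaja, A. Rapinchuk, J. Ren, U. Zannier, *Non-virtually abelian anisotropic linear groups are not boundedly generated*, Invent. Math. **227** (2022), 1–26.

[De] V. Deodhar, *On central extensions of rational points of algebraic groups*, Amer. J. Math. **100** (1978), 303–386.

[GK] Ś. Gal, J. Kędra, *On bi-invariant word metrics*, arXiv:1102.0423.

[KLM] J. Kędra, A. Libman, B. Martin, *Strong and uniform boundedness of groups*, arXiv:1808.01815.

[Kn] M. Kneser, *Normalteiler ganzzahliger Spingruppen*, J. Reine Angew. Math. **311/312** (1979), 191–214.

[Knus] M.-A. Knus, *Quadratic and Hermitian Forms over Rings*, Springer, 1991.

[LL] R. Lawther, M. Liebeck, *On the diameter of a Cayley graph of a simple group of Lie type based on a conjugacy class*, J. Combin. Theory Ser. A **83** (1998), 118–137.

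[Mar] G. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.

[Mat] H. Matsumoto, *Sur les sous-groupes arithmétiques des groupes semi-simples déployés*, Ann. Sci. École Norm. Sup. **2** (1969), 1–62.

[Mo] D. Witte Morris, *Bounded generation of $\mathrm{SL}(n,A)$ (after D. Carter, G. Keller and E. Paige)*, New York J. Math. **13** (2007), 383–421.

[PlR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.

[PR1] G. Prasad, A. Rapinchuk, *Computation of the metaplectic kernel*, Publ. Math. IHES **84** (1996), 91–187.

[PR2] G. Prasad, A. Rapinchuk, *On the congruence kernel for simple algebraic groups*, Proc. Steklov Inst. Math. **292** (2016), 216–246.

[Su] A. Suslin, *Torsion in $K_2$ of fields*, K-Theory **1** (1987), 5–29.

[Ta] O. Tavgen, *Bounded generation of Chevalley groups over rings of algebraic $S$-integers*, Math. USSR-Izv. **36** (1991), 101–128.
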